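\documentclass[11pt]{amsart}
\usepackage[margin=2.3cm]{geometry}
\usepackage{amssymb,amsthm,hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Ll}{\mathcal L}
\newcommand{\M}{\mathcal M}
\newcommand{\B}{\mathcal B}
\newcommand{\F}{\mathcal F}
\newcommand{\E}{\mathcal E}
\newcommand{\Nn}{\mathcal N}
\newcommand{\Cc}{\mathcal C}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\step}[1]{\smallskip\noindent\underline{\sc Step #1}:}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\rad}{rad}

\title[A Nonlinear Commutator Lemma and the Continuity Equation]{A Nonlinear Commutator Lemma,\\ with Applications to the Exact Range of Uniqueness\\ for the Continuity Equation}
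\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine all exponents $p,q,r,s\in[1,\infty]$ for which the continuity equation in $\R^n$, with a vector field in $L^r_tW^{1,p}_x$ of bounded divergence, has at most one weak solution in $L^s_tL^q_x$. No sign condition is imposed, and all endpoints are settled. The optimal condition in time depends on the spatial exponents: for instance, locally integrable solutions are unique exactly when $p>n$ and $\frac1r+\frac{n-1}p\le1$. For $p>n$ the same inequality characterizes the almost everywhere triviality of forward-backward integral curves, which answers a question of Caravenna and Crippa. Uniqueness follows from a local renormalization criterion, which also covers $BV$ vector fields and is proved by replacing convolution with a bounded nonlinear functional. In the critical case $(p,q)=(n,1)$ we prove a non-uniqueness conjecture of Huysmans, with a continuous vector field and with densities in $L(\log L)^{1-\delta}$.
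\end{abstract}

\maketitle

\section{Introduction}

\subsection{The continuity equation and its flow}
Let $n\ge2$. We study the Cauchy problem
\begin{equation}\label{e:pde}
\partial_tu+\diver(bu)=0\quad\text{in }(0,T)\times\R^n,\qquad u(0,\cdot)=u_0,
\end{equation}
for vector fields such that
\begin{subequations}\label{e:b}
\begin{align}
b&\in L^r\big([0,T];W^{1,p}_{\rm loc}(\R^n;\R^n)\big),\label{e:b-a}\\
\diver b&\in L^1\big([0,T];L^\infty(\R^n)\big),\label{e:b-b}\\
\frac{|b|}{1+|x|}&\in L^1\big([0,T];L^1(\R^n)\big)+L^1\big([0,T];L^\infty(\R^n)\big).\label{e:b-c}
\end{align}
\end{subequations}
A \emph{weak solution} is a function $u$, with $u$ and $bu$ in $L^1_{\rm loc}([0,T]\times\R^n)$, which satisfies \eqref{e:pde} when tested against $C_c^\infty([0,T)\times\R^n)$. It is \emph{renormalized} if
\begin{equation}\label{e:ren}
\partial_t\beta(u)+\diver\big(b\,\beta(u)\big)=\big(\beta(u)-u\beta'(u)\big)\diver b
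\end{equation}
in distributions, for all $\beta\in C^1(\R)$ such that $\beta(z)$ and $z\beta'(z)$ are bounded. Under \eqref{e:b} there is a unique regular Lagrangian flow $X$ of $b$, and $X(t,\cdot)$ is essentially invertible and distorts Lebesgue measure by bounded factors \cite{DPL,AMB}. The solution is \emph{Lagrangian} if
\begin{equation}\label{e:lag}
u(t,X(t,x))=u_0(x)\exp\Big(-\int_0^t\diver b(\tau,X(\tau,x))\,d\tau\Big)\qquad\text{for a.e. }(t,x).
\end{equation}
We ask for which exponents every weak solution in $L^s([0,T];L^q_{\rm loc}(\R^n))$ has these properties. Throughout the paper
\[
\alpha:=1-\frac1n .
\]

\subsection{The DiPerna-Lions theory and its extensions}
The commutator estimate of DiPerna and Lions \cite{DPL} applies when $\frac1p+\frac1q\le1$ and $\frac1r+\frac1s\le1$. Caravenna and Crippa \cite[Theorem 1.1]{CC} treated the case $q=s=1$, $r=\infty$, $p>n$, under the additional hypothesis that the forward-backward integral curves of $b$ are trivial for almost every initial point. They asked whether this hypothesis always holds for $p>n$ and $r=1$ \cite[Question 1.6]{CC}. For nonnegative solutions and $(r,s)=(1,\infty)$, Bru\`e, Colombo and De Lellis \cite{BCD} proved uniqueness when $\frac1p+\frac\alpha q<1$.

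Two very recent papers, both set on the torus, obtain uniqueness of signed solutions under the spatial condition
\begin{equation}\label{e:space}
\frac1p+\frac\alpha q\le1,\qquad(p,q)\ne(n,1).
\end{equation}
Colombo and Sorella \cite{CS} state it for $(r,s)=(1,\infty)$, and they verify the hypothesis of \cite{CC} when $r=\infty$ and $p>n$. Huysmans \cite{H} proves it, for divergence-free fields, whenever
\begin{equation}\label{e:H}
\frac1r+\frac\alpha s\le1,
\end{equation}
and observes that \eqref{e:H} is optimal when equality holds in \eqref{e:space}. It is not optimal in general: if $p=\infty$, no condition on $r$ and $s$ is needed.

\subsection{Main results of this paper}
We show that the coefficient $\alpha$ in \eqref{e:H} has to be replaced by
\[
\theta=\theta(p,q):=\frac{\alpha}{p\,(1-\alpha/q)},
\]
which is smaller than $\alpha$ whenever the inequality in \eqref{e:space} is strict. This gives a complete classification.

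\begin{theorem}\label{T:main}
Let $p,q,r,s\in[1,\infty]$.
\begin{enumerate}
\item Assume \eqref{e:space} and
\begin{equation}\label{e:time}
\frac1r+\frac{\theta(p,q)}s\le1 .
\end{equation}
For every $b$ as in \eqref{e:b} and every $u_0\in L^1_{\rm loc}(\R^n)$, problem \eqref{e:pde} has at most one weak solution in $L^s([0,T];L^q_{\rm loc}(\R^n))$. Such a solution is renormalized and Lagrangian, and it exists if $u_0\in L^q(\R^n)$.
\item If \eqref{e:space} or \eqref{e:time} fails, there is a compactly supported divergence-free $b\in L^r_tW^{1,p}_x$ for which \eqref{e:pde} has two distinct weak solutions in $L^s_tL^q_x$ with the same initial datum.
\end{enumerate}
\end{theorem}

\begin{remark}
In the class $L^1_{\rm loc}([0,T]\times\R^n)$ considered in \cite{CC}, the two conditions read
\begin{equation}\label{e:L1}
p>n,\qquad\frac1r+\frac{n-1}p\le1 .
\end{equation}
The least admissible $r$ is thus $p/(p-n+1)$, which tends to $1$ as $p\to\infty$, whereas \eqref{e:H} requires $r\ge n$. The restriction on $r$ is caused by changes of sign, since nonnegative solutions are unique for $p>n$ and $r=1$ \cite[Corollary 5.4]{CC}.
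\end{remark}

Part (1) comes from a local criterion which involves no exponents and no bound on the divergence. We write $\M$ for the maximal operator in the space variable and $u_t=u(t,\cdot)$.

\begin{theorem}\label{T:ren}
Let $I$ be a bounded open interval and $\Omega\subset\R^n$ a bounded open set. Let $b\in L^1(I;BV(\Omega;\R^n))$ with $\diver b\in L^1(I\times\Omega)$. Assume that $u,bu\in L^1(I\times\Omega)$ and $\partial_tu+\diver(bu)=0$ in $I\times\Omega$, and extend $u$ by zero outside $\Omega$. If there is a nonnegative $\Lambda\in L^1(I)$ such that
\begin{equation}\label{e:crit}
\int_I\int_\Omega(\M u_t)^\alpha\,d\big(|Db_t|-\Lambda(t)\Ll^n\big)^+\,dt<\infty,
\end{equation}
then $u$ is renormalized in $I\times\Omega$.
\end{theorem}

\begin{remark}
The weight $(\M u)^\alpha$ was introduced in \cite[Theorem 1.3]{H}, where \eqref{e:crit} with $\Lambda=0$ is shown to imply uniqueness for divergence-free Sobolev fields. Theorem~\ref{T:ren} is more general in two main respects. First, the part of $Db$ below the level $\Lambda(t)$ is not weighted at all, and this is the source of \eqref{e:time}. Second, $Db$ may have a singular part, so that Ambrosio's renormalization theorem for bounded solutions \cite{AMB} is included.
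\end{remark}

We next turn to the question in \cite{CC}. Let $b$ be bounded and continuous in space. A \emph{forward-backward integral curve} of $b$ is a Lipschitz curve $(\tau,y):[0,S]\to[0,T]\times\R^n$ with $|\dot\tau|=1$ and $\dot y=\dot\tau\,b(\tau,y)$ almost everywhere. It is \emph{trivial} if it stays on the graph of one integral curve of $b$.

\begin{theorem}\label{T:fb}
Let $n<p<\infty$ and $1\le r\le\infty$.
\begin{enumerate}
\item If \eqref{e:L1} holds and $b$ is bounded and satisfies \eqref{e:b}, then for a.e.\ $x$ all forward-backward integral curves starting at $(0,x)$ are trivial.
\item If \eqref{e:L1} fails, there is a continuous, compactly supported, divergence-free $b\in L^r_tW^{1,p}_x$ such that a nontrivial forward-backward integral curve starts at $(0,x)$ for a.e.\ $x$ in a nonempty open set.
\end{enumerate}
\end{theorem}

In particular, the answer to \cite[Question 1.6]{CC}, which is posed for $r=1$, is negative for every finite $p>n$.

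\subsection{Examples of non-uniqueness}
After the convex integration examples of \cite{MS,MSa}, Bru\`e, Colombo and Kumar \cite[Theorem 1.1]{BCK} proved the following: if $\frac1p+\frac\alpha q>1$, there is a compactly supported divergence-free $b\in C_t(W^{1,p}\cap L^{q'})$ with two distinct nonnegative solutions in $C_tL^q$ having the same initial datum. We use this result as it stands.

Non-uniqueness through concentration in time was discovered by Cheskidov and Luo \cite{CL,CL2}. Wu \cite{W} quantified it, and on the torus non-uniqueness in the complement of \eqref{e:time} is essentially his result. Theorem~\ref{T:main} shows that this range cannot be enlarged. In \S\ref{s:time} we give a short version of the construction, because we need compact support, all values of the exponents, and in one case a continuous vector field.

There remains the pair $(p,q)=(n,1)$. It is remarked in \cite[Remark 1.2]{CS} that the method of \cite{BCK} can be adapted to give non-uniqueness in $L^\infty_tL^1_x$. Huysmans \cite[Conjecture 1.4]{H} conjectured that, for some divergence-free field in $C_tW^{1,n}_x$ on the torus, there is a nonzero solution in $C_tL^1_x$ which is compactly supported in time and bounded below by $-1$. We prove a stronger statement. Let $Q=(-\frac12,\frac12)^n$.

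\begin{theorem}\label{T:corner}
For every $\delta\in(0,1)$ there are a continuous divergence-free field $b\in C([0,1];W^{1,n}(\R^n;\R^n))$ and a nonnegative weak solution $u\in C([0,1];L^1(\R^n))$, both supported in $[0,1]\times\overline Q$, such that
\[
u(0,\cdot)=\mathbf 1_Q,\qquad u(1,\cdot)=2^n\mathbf 1_{Q/2},\qquad\sup_t\int u\,\log^{1-\delta}(2+u)\,dx<\infty .
\]
\end{theorem}

\begin{remark}
The function $\mathbf 1_Q$ is a second, stationary solution. Running $u-\mathbf 1_Q$ forward and then backward in time, and periodizing, proves the conjecture. One cannot take $\delta=0$: if $u\in L^\infty_t(L\log L)$, then $(\M u)^\alpha\in L^\infty_tL^{n/(n-1)}_{\rm loc}$, and \eqref{e:crit} holds with $\Lambda=0$.
\end{remark}

\subsection{Strategy of the proof of Theorem~\ref{T:ren}}
The classical argument approximates $\beta(u)$ by $\beta(u*\eta_\rho)$, and the resulting commutator is estimated linearly in $u$. We apply instead a bounded nonlinear functional to the blow-up $z\mapsto u(t,x+\rho z)$. It is built from the least cost $\Psi(f)$ of a flux with divergence $f$, where any ball may be removed from the domain at a price equal to its radius. By minimality, the cost of an optimal configuration is distributed like a measure with linear growth and with total mass at most one, however large $f$ is. The linear growth produces the exponent $\alpha$. The bound on the mass makes the effect of a Lipschitz field independent of the size of $u$, and this produces the free level $\Lambda$.

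Several ingredients have antecedents. Differentiating a minimal cost in time, with a packing estimate derived from minimality, is the method of \cite{CS}, where the cost is that of matching finitely many points. The mollification at a scale depending on the solution, in Step 2 of Theorem~\ref{T:comm}, is that of \cite[\S2]{H}. The merging of balls is familiar from Ginzburg-Landau theory \cite{J,Sa}, and the anisotropic treatment of the singular part follows \cite{AMB}.

We introduce $\Psi$ in \S\ref{s:cost} and estimate its variation in \S\ref{s:comm}. The examples are in \S\ref{s:ex}. Theorems \ref{T:ren}, \ref{T:fb} and \ref{T:main} are proved in \S\ref{s:app}.

\section{Fluxes, balls, and a bounded cost functional}\label{s:cost}

We denote by $B_\rho(x)$ the open ball, $B_\rho=B_\rho(0)$, and by $\eta_\rho$ a standard even mollifier supported in $B_\rho$. Matrices carry the operator norm. For $v\in BV$ we write $Dv=\nabla v\,\Ll^n+D^sv$. The maximal function $\M\mu(x)=\sup_{\rho>0}|\mu|(B_\rho(x))/|B_\rho|$ is defined at every point, and functions and measures are extended by zero outside their domain. Unless we say otherwise, $C$ depends only on $n$.

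\subsection{Classical inequalities}
Let $f\in L^1(\R^n)$, let $E$ be a measurable set, $B$ a ball, $y\in\R^n$ and $1\le q\le\infty$. Then
\begin{gather}
\int_E(\M f)^\alpha\le C_q\,|E|^{1-\alpha/q}\norm f_{L^q}^\alpha,\label{e:kol}\\
\int_B(1+\M f)^\alpha\le C|B|\inf_B\,(1+\M f)^\alpha,\label{e:A1}\\
\int_E\frac{|f(z)|}{|z-y|^{n-1}}\,dz\le C\norm f_{L^1(E)}^{1/n}\,\M f(y)^\alpha .\label{e:hed}
\end{gather}
The first is Kolmogorov's consequence of the weak type bound. The second is due to Coifman and Rochberg \cite{CR}. It holds with a true infimum: apply \eqref{e:kol} with $q=1$ to $f\mathbf 1_{2B}$, and note that the maximal function of the remaining part of $f$ is at most $C\inf_B\M f$ on $B$. The third is Hedberg's inequality \cite{He}, obtained by minimizing the bound $C\rho\M f(y)+\rho^{1-n}\norm f_{L^1(E)}$ over $\rho$.

We also recall that, if $v\in BV(B)$ with $B=B_\rho(x)$, then for $z,z'\in B$ outside a negligible set
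\begin{gather}
|v(z)-v*\eta_\rho(x)|\le C\int_B\frac{d|Dv|(y)}{|z-y|^{n-1}}\le C\rho\,\M|Dv|(z),\label{e:pot}\\
|v(z)-v(z')|\le C|z-z'|\big(\M|Dv|(z)+\M|Dv|(z')\big).\label{e:LL}
\end{gather}

\subsection{The cost functional}
Let $\mathcal X$ be the space of distributions in $B_1$ of the form $f=\diver F$ with $F\in L^1(B_1;\R^n)$, and let $\norm f_*$ be the infimum of $\norm F_{L^1}$ over all such $F$. Using the Newtonian potential we see that $L^1(B_1)\subset\mathcal X$ and $\norm f_*\le C\norm f_{L^1}$.

\begin{definition}[Competitors and cost]
Let $f\in\mathcal X$ and $0<R\le1$. A \emph{competitor} for $f$ in $B_R$ is a pair $(F,\B)$, where $F\in L^1(B_R;\R^n)$ satisfies $\diver F=f$ in $B_R$, and $\B$ is a finite, possibly empty, family of closed balls of $\R^n$. Its cost is
\[
\mathbb M(F,\B)=\int_{B_R\setminus\bigcup\B}|F|+\sum_{B\in\B}\rad(B).
\]
We let $\Psi_R(f)$ be the infimum of the cost over all competitors, and $\Psi(f)=\int_0^1\Psi_R(f)\,dR$.
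\end{definition}

\begin{lemma}\label{l:basic}
The function $R\mapsto\Psi_R(f)$ is nondecreasing, $0\le\Psi_R\le R$, $\Psi(0)=0$, and
\begin{equation}\label{e:lip}
|\Psi(f)-\Psi(g)|\le\norm{f-g}_* .
\end{equation}
If $f\in L^1(B_1)$, then
\begin{equation}\label{e:low}
\Psi_R(f)\ge\int_0^R\min\Big\{\frac12,\Big|\int_{B_\rho}f\Big|\Big\}\,d\rho .
\end{equation}
\end{lemma}

\begin{proof}
Competitors can be restricted to smaller balls, and the family $\{\overline B_R\}$ has cost $R$. If $(F,\B)$ is a competitor for $f$ and $\diver G=g-f$, then $(F+G,\B)$ is a competitor for $g$; this gives \eqref{e:lip}. For \eqref{e:low}, the radii $\rho$ such that $\partial B_\rho$ meets $\bigcup\B$ form a set of measure at most $2\sum\rad(B)$. For almost every other $\rho<R$ we use $\int_{\partial B_\rho}|F|\ge|\int_{B_\rho}f|$.
\end{proof}

For $G\in L^1(B_1;\R^n)$ set
\[
\partial\Psi(f;G)=\limsup_{h\downarrow0}\frac{\Psi(f-h\diver G)-\Psi(f)}h .
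\]
By \eqref{e:lip},
\begin{equation}\label{e:dini}
\partial\Psi(f;G)\le\partial\Psi(f;G')+\norm{G-G'}_{L^1(B_1)} .
\end{equation}
Let $\F$ be the set of nonnegative measures $\mu$ on $\R^n$ such that $\mu(B_\rho(z))\le\min\{\rho,1\}$ for all $z$ and $\rho$. The right hand side of the next estimate does not depend on $f$.

\begin{lemma}\label{l:var}
For all $f\in L^1(B_1)$ and $v\in C_c^\infty(\R^n;\R^n)$,
\[
\partial\Psi(f;vf)\le C[v],\qquad\text{where}\quad[v]:=\norm v_{L^\infty}+\sup_{\mu\in\F}\int|Dv|\,d\mu .
\]
\end{lemma}

\begin{proof}
Let $V=\norm v_{L^\infty}$, and let $h>0$ be so small that $hV<1$ and $\Phi_h={\rm id}+hv$ is a diffeomorphism of $\R^n$. Fix $R\in(hV,1]$ and $\eps>0$, and take a competitor $(F,\B)$ for $f$ in $B_R$ of cost at most $\Psi_R(f)+\eps$. Two closed balls which meet are contained in a ball whose radius is the sum of their radii. After finitely many such replacements we may assume that the balls of $\B$ are disjoint.

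For $B\in\B$ with center $a$, let $S_B$ be a radius of $B$ through a maximum point of $|v-v(a)|$ on $B$. The measure
\[
\mu_\eps=|F|\,\Ll^n|_{B_R\setminus\bigcup\B}+\sum_{B\in\B}\mathcal H^1|_{S_B}
\]
has total mass $\mathbb M(F,\B)\le1+\eps$.

\step1 We claim that $\mu_\eps(D)\le C\rho+\eps$ for every closed ball $D$ of radius $\rho$. Remove from $\B$ the balls contained in the concentric ball $3D$, and add $3D$. Since $(F,\B)$ is $\eps$-minimal,
\[
\int_{(3D\cap B_R)\setminus\bigcup\B}|F|+\sum_{B\in\B,\ B\subset3D}\rad(B)\le3\rho+\eps .
\]
A ball of $\B$ which meets $D$ and is not contained in $3D$ has radius larger than $\rho$, so it contains a ball of radius $\rho$ lying in $3D$. By disjointness there are at most $3^n$ such balls, and each contributes at most $2\rho$ to $\mu_\eps(D)$. This proves the claim. Hence every weak$^*$ limit point of $\mu_\eps$ as $\eps\to0$ belongs to $C\F$, and
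\[
\limsup_{\eps\to0}\int|Dv|\,d\mu_\eps\le C[v].
\]

\step2 We push the competitor forward. The field $F'=(\Phi_h)_\#(D\Phi_h\,F)$ is integrable and has divergence $(\Phi_h)_\#f$ in $\Phi_h(B_R)\supset B_{R-hV}$. For $B\in\B$, the set $\Phi_h(B)$ lies in a closed ball of radius $\rad(B)+h\int_{S_B}|Dv|\,d\mathcal H^1$. These balls and $F'$ form a competitor in $B_{R-hV}$ of cost at most $\mathbb M(F,\B)+h\int|Dv|\,d\mu_\eps$. Letting $\eps\to0$ we obtain
\[
\Psi_{R-hV}\big((\Phi_h)_\#f\big)\le\Psi_R(f)+Ch[v].
\]
We integrate over $R\in(hV,1)$. The radii between $1-hV$ and $1$ contribute at most $hV$ to $\Psi((\Phi_h)_\#f)$, so $\Psi((\Phi_h)_\#f)\le\Psi(f)+Ch[v]$. Finally $(\Phi_h)_\#f=f-h\diver G_h$, where $G_h=\frac1h\int_0^h(\Phi_\tau)_\#(vf)\,d\tau$ tends to $vf$ in $L^1$. We conclude by \eqref{e:lip}.
\end{proof}

\section{The nonlinear commutator lemma}\label{s:comm}

\subsection{Variation of the cost along rough vector fields}
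For $f\in L^1(B_1)$ and $v\in BV(B_2;\R^n)$ define
\[
\E(f,v)=\norm v_{L^1(B_2)}+\inf_{\Lambda\ge0}\Big\{\Lambda+\int_{B_2}(1+\M f)^\alpha\,d\big(|Dv|-\Lambda\Ll^n\big)^+\Big\}.
\]

\begin{theorem}[Nonlinear commutator lemma]\label{T:comm}
If $\E(f,v)<\infty$, then $vf\in L^1(B_1)$ and
\[
\partial\Psi(f;vf)\le C\,\E(f,v).
\]
\end{theorem}

\begin{proof}
The infimum may be restricted to $\Lambda>0$. Fix such a $\Lambda$ and write
\[
w=(1+\M f)^\alpha,\qquad\nu=(|Dv|-\Lambda\Ll^n)^+,\qquad e=\norm v_{L^1(B_2)}+\Lambda+\int_{B_2}w\,d\nu .
\]
We may assume $e<\infty$. By Lemma~\ref{l:var} and \eqref{e:dini}, it suffices to find $\widetilde v\in C_c^\infty(\R^n;\R^n)$ with
\begin{equation}\label{e:goal}
[\widetilde v]+\norm{(v-\widetilde v)f}_{L^1(B_1)}\le Ce .
\end{equation}

\step1 \emph{Lipschitz truncation.} Let $E=\{z\in B_2:\M\nu(z)>\Lambda\}$. On $B_2\setminus E$ we have $\M|Dv|\le2\Lambda$. By \eqref{e:pot}, \eqref{e:LL} and McShane's lemma there is a $C\Lambda$-Lipschitz field $v_1$ on $\R^n$, with $|v_1|\le Ce$, which equals $v$ a.e.\ in $B_2\setminus E$. Set $v_2=v-v_1$. Since $\nabla v_2=0$ a.e.\ in $B_2\setminus E$,
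\[
|Dv_2|\le\nu+C\Lambda\,\Ll^n|_E .
\]
Vitali's lemma gives disjoint balls $B^i$ with $\nu(B^i)>\Lambda|B^i|$ and $E\subset\bigcup5B^i$. By \eqref{e:A1},
\[
\Lambda\int_Ew\le C\Lambda\sum_i|B^i|\inf_{B^i}w\le C\int w\,d\nu .
\]
Therefore
\begin{equation}\label{e:v2}
\norm{v_2}_{L^1(B_2)}+\int_{B_2}w\,d|Dv_2|\le Ce .
\end{equation}

\step2 \emph{Mollification at a variable scale.} Let
\[
\ell(z)=\max\Big\{\rho\in(0,1]:\int_{B_\rho(z)}|f|\le1\Big\}.
\]
This function is $1$-Lipschitz and bounded away from zero. If $\ell(z)<1$, the integral over $B_{\ell(z)}(z)$ equals $1$. Hence $\ell^{1-n}\le Cw$ everywhere.

For $z\in B_{3/2}$ set $\bar v(z)=v_2*\eta_{\ell(z)/2}(z)$. If $|y-z|<\ell(z)/2$, then $y\in B_2$ and $\ell(z)/2\le\ell(y)\le3\ell(z)/2$; in particular $|y-z|<\ell(y)$. The derivatives of $v_2*\eta_\rho(z)$ in $z$ and in $\rho$ are bounded by $C\rho^{-n}|Dv_2|(B_\rho(z))$. Thus $\bar v$ is Lipschitz, and $|D\bar v|\le Cm$ a.e.\ in $B_{3/2}$, where
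\[
m(z)=\int_{B_2}\ell(y)^{-n}\,\mathbf 1_{\{|z-y|<\ell(y)\}}\,d|Dv_2|(y).
\]
For every $\mu\in\F$, Fubini's theorem and \eqref{e:v2} give
\begin{equation}\label{e:m}
\int m\,d\mu\le\int_{B_2}\ell^{1-n}\,d|Dv_2|\le Ce .
\end{equation}
Next we use \eqref{e:pot} at the center of $B_{\ell(z)/2}(z)$, which is legitimate at every Lebesgue point $z$ of $v_2$. Together with \eqref{e:hed} and the definition of $\ell$, it gives
\begin{equation}\label{e:err}
\int_{B_1}|v_2-\bar v||f|\le C\int_{B_2}\int_{B_{\ell(y)}(y)}\frac{|f(z)|}{|z-y|^{n-1}}\,dz\,d|Dv_2|(y)\le C\int_{B_2}w\,d|Dv_2|\le Ce .
\end{equation}
The same pointwise bound gives $\int_{B_1}|v_2-\bar v|\le C|Dv_2|(B_2)$, so $\norm{\bar v}_{L^1(B_1)}\le Ce$.

\step3 \emph{Conclusion.} Let $0<\eps<1/4$. As $\F$ is invariant under translations, \eqref{e:m} implies
\[
\int_{B_{5/4}}|D(\bar v*\eta_\eps)|\,d\mu\le Ce\qquad\text{for all }\mu\in\F .
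\]
One third of the length measure on any segment in $B_{5/4}$ belongs to $\F$. So the oscillation of $\bar v*\eta_\eps$ on $B_{5/4}$ is at most $Ce$, and by the $L^1$ bound the same holds for its supremum. Fix $\chi\in C_c^\infty(B_{5/4})$ equal to $1$ on $B_1$, and put $\widetilde v=\chi\,((v_1+\bar v)*\eta_\eps)$. Since the measures in $\F$ have mass at most one, $[\widetilde v]\le Ce$. As $\eps\to0$, $\widetilde v$ tends to $v_1+\bar v$ uniformly on $B_1$. Hence \eqref{e:goal} follows from \eqref{e:err} for small $\eps$.
\end{proof}

\subsection{Evolution of the cost}
Let $I$ be a bounded open interval, and assume that
\begin{equation}\label{e:fH}
f,H\in L^1(I\times B_1),\qquad\partial_tf+\diver H=0\quad\text{in }I\times B_1 .
\end{equation}
After a change on a negligible set of times, $f_{t'}-f_t=-\diver\int_t^{t'}H_\tau\,d\tau$ for all $t,t'$. So $t\mapsto f_t\in\mathcal X$ is absolutely continuous, and at each Lebesgue point of $t\mapsto H_t\in L^1(B_1)$
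\begin{equation}\label{e:taylor}
\norm{f_{t+h}-f_t+h\diver H_t}_*=o(|h|).
\end{equation}

\begin{corollary}\label{c:evol}
Under \eqref{e:fH}, the function $t\mapsto\Psi(f_t)$ is absolutely continuous. For a.e.\ $t$ and every $v\in BV(B_2;\R^n)$,
\[
\Big|\frac d{dt}\Psi(f_t)\Big|\le C\,\E(f_t,v)+\norm{H_t-vf_t}_{L^1(B_1)} .
\]
\end{corollary}

\begin{proof}
Absolute continuity follows from \eqref{e:lip}. By \eqref{e:taylor}, $\pm\frac d{dt}\Psi(f_t)=\partial\Psi(f_t;\pm H_t)$ for a.e.\ $t$. Apply \eqref{e:dini} and Theorem~\ref{T:comm} to $\pm v$.
\end{proof}

We now turn $\Psi$ into a substitute for $\beta(u*\eta_\rho)$. Identify real numbers with constant functions on $B_1$. By Lemma~\ref{l:basic}, the function $c\mapsto\Psi(c)$ is continuous, vanishes at $0$, and is bounded away from zero outside every neighborhood of $0$. Given $\eps>0$, we can therefore choose a nonnegative $\zeta\in C_c^\infty(\R)$ such that
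\begin{equation}\label{e:kappa}
\kappa(c):=\zeta(\Psi(c))\quad\text{is a probability density supported in }[-\eps,\eps].
\end{equation}
For $\beta\in C_c(\R)$ define
\[
\Nn_\beta(f)=\int_\R\zeta\big(\Psi(f-k)\big)\,\beta(k)\,dk .
\]
This functional is bounded and Lipschitz on $\mathcal X$, and $\Nn_\beta(c)=\kappa*\beta(c)$ for constants $c$.

\begin{lemma}\label{l:N}
Let $\beta\in C^1_c(\R)$, and assume \eqref{e:fH} with $H_t=v_tf_t$ and $v_t\in BV(B_2;\R^n)$. Then $t\mapsto\Nn_\beta(f_t)$ is absolutely continuous. For a.e.\ $t$ and every $n\times n$ matrix $A$,
\begin{gather}
\Big|\frac d{dt}\Nn_\beta(f_t)\Big|\le C\,\E(f_t,v_t),\label{e:N1}\\
\Big|\frac d{dt}\Nn_\beta(f_t)+\operatorname{tr}A\;\Nn_{\beta'}(f_t)\Big|\le C\int_{B_1}|v_tf_t-Az|\,dz,\label{e:N2}
\end{gather}
where $C$ depends only on $n$, $\beta$ and $\zeta$.
\end{lemma}

\begin{proof}
For each $k$, the pair $(f-k,H)$ satisfies \eqref{e:fH}. Moreover $\E(f_t-k,v_t)\le(1+|k|)\E(f_t,v_t)$ and $\norm{H_t-v_t(f_t-k)}_{L^1}\le|k|\,\E(f_t,v_t)$. So \eqref{e:N1} follows from Corollary~\ref{c:evol} and Fubini's theorem. For \eqref{e:N2}, formula \eqref{e:taylor} gives
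\[
\norm{f_{t+h}-(f_t-h\operatorname{tr}A)}_*\le|h|\int_{B_1}|H_t-Az|\,dz+o(|h|).
\]
It remains to note that $\Nn_\beta(f+c)=\Nn_{\beta(\cdot+c)}(f)$, whose derivative at $c=0$ is $\Nn_{\beta'}(f)$.
\end{proof}

\section{Two constructions of non-Lagrangian solutions}\label{s:ex}

\subsection{The critical pair $(p,q)=(n,1)$}
As in \cite{BCK}, we move small cubes a few at a time and insert rescaled copies of the construction between the moves. The gain of a power available for $p<n$ is replaced here by the gain of a logarithm, which we exploit through doubly exponential scales.

\begin{lemma}\label{l:block}
Let $\xi\in\R^n$ and $0<\ell<D$, with $\Gamma:=\log\frac D{\sqrt n\,\ell}\ge1$. There is a divergence-free $W\in C_c^\infty(DQ;\R^n)$ such that $W=\xi$ on $\ell Q$, $\norm W_{L^\infty}\le C|\xi|$ and $\norm{\nabla W}_{L^n}\le C|\xi|\,\Gamma^{-\alpha}$.
\end{lemma}

\begin{proof}
Fix a smooth function $h$ equal to $1$ on $(-\infty,-1]$ and to $0$ on $[-\frac12,\infty)$. Let $\chi(x)=h(\Gamma^{-1}\log(2|x|/D))$, and for $\xi=e_1$ take $W=\partial_2(x_2\chi)e_1-\partial_1(x_2\chi)e_2$. Then $W$ is supported in $B_{D/2}$, equals $e_1$ on $B_{\sqrt n\ell/2}$, and satisfies $|W|\le C$ and $|\nabla W|\le C/(\Gamma|x|)$. Thus $\int|\nabla W|^n\le C\Gamma^{1-n}$. For general $\xi$, rotate and multiply by $|\xi|$.
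\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:corner}]
Fix an odd integer $K\ge\max\{5,n\}$ with $(16K)^{1-\delta}<K$, and set
\[
k=K^2,\qquad L=16K,\qquad\ell_j=k^{-j}\exp(-L^j)\quad(j\ge0).
\]
A \emph{packet of level $j$} is a mass $k^{-nj}$ spread uniformly on a cube $c+aQ$ of side $a\in[\ell_j,k^{-j}]$. A \emph{task of level $j$} consists in turning such a packet into a concentric one, of side $a'\in[\ell_j,k^{-j}]$, during a time interval of length $(3K)^{-j}$. Its \emph{container} is the larger of the two cubes. We have to perform the task of level $0$ with $c=0$, $a=1$ and $a'=\frac12$.

\step1 \emph{Reduction of a task to tasks of the next level.} We describe the case $c=0$, $a\ge a'$; the case $a<a'$ is obtained by reversing time. For $i\in\Z^n$ with $|i|_\infty<k/2$, consider the cells
\[
S_i=\frac ak(i+Q),\qquad S_i'=\frac{a'}k(i+Q).
\]
The initial packet is a sum of packets of level $j+1$ on the cells $S_i$, and the final one is a sum of such packets on the cells $S'_i$. List the $k^n$ indices by nondecreasing Euclidean norm and cut the list into $K$ consecutive groups of equal size. Divide the time interval into $3K$ equal parts. We treat the groups in order, using three parts for each. Simultaneously for all $i$ in the current group:
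\begin{itemize}
\item[(A)] we perform in $S_i$ the task of level $j+1$ from side $a/k$ to side $\ell_{j+1}$;
\item[(B)] we translate the resulting packet so that its center is $\vartheta(t)i/k$, where $\vartheta$ goes smoothly and monotonically from $a$ to $a'$, is constant near the endpoints, and satisfies $|\dot\vartheta|\le2a(3K)^{j+1}$;
\item[(C)] we perform in $S_i'$ the task of level $j+1$ from side $\ell_{j+1}$ to side $a'/k$.
\end{itemize}
The translation in (B) is produced by the field $\dot\vartheta(t)W(x-\vartheta(t)i/k)$, with $W$ given by Lemma~\ref{l:block} for $\xi=i/k$, $\ell=\ell_{j+1}$ and $D=a'/k$. Here $\Gamma\ge L^{j+1}-L^j-\log\sqrt n\ge L^j$. This field is supported in
\[
P_i(t)=\frac{\vartheta(t)}k\,i+\frac{a'}kQ .
\]

The cubes $P_i(t)$ are pairwise disjoint and lie in the container. If $P_i(t)$ meets $S_{i'}$, then $|\vartheta i_l-ai'_l|<a$ for each coordinate $l$. Since $\vartheta\le a$, either $i'_l=i_l$ or $|i'_l|<|i_l|$. Hence $i'=i$ or $|i'|<|i|$. If $P_i(t)$ meets $S'_{i'}$, then $|\vartheta i_l-a'i'_l|<a'$ for each $l$, and since $\vartheta\ge a'$ we get $i'=i$ or $|i'|>|i|$. Note also that $P_i=S'_i$ when $\vartheta=a'$.

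While a group is treated, the remaining mass rests on the cells $S'_{i'}$ of earlier groups and on the cells $S_{i'}$ of later groups. By the preceding paragraph these cells are disjoint from each other, and from $S_i$, $P_i(t)$ and $S'_i$ for all $i$ in the current group. So the resting mass is not disturbed, and the containers of the new tasks hold no other mass.

\step2 \emph{The approximations.} Iterating Step 1, we obtain at level $j$ a family of $(2K)^j$ non-overlapping time intervals. In each of them $(k^n/K)^j$ translates of one task take place in disjoint containers, and they involve a total mass $K^{-j}$. Define $(u_j,b_j)$ by carrying out the translations (B) of all tasks of level less than $j$. During the tasks of level $j$, set $b_j=0$ and interpolate linearly in time between the initial and the final packets.

Then $b_j$ is smooth, divergence-free and compactly supported in $(0,1)\times Q$. The density $u_j\in C([0,1];L^1)$ has the required initial and final values, and
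\begin{equation}\label{e:uj}
0\le u_j\le\exp(nL^j),\qquad\sup_t\norm{u_{j+1}-u_j}_{L^1}\le2K^{-j}.
\end{equation}
The continuity equation fails only in the $(2k^n)^j$ tasks of level $j$. Each of them rearranges a mass $k^{-nj}$ within a set of diameter at most $\sqrt n\,k^{-j}$. The error in the weak formulation with test function $\varphi$ is therefore at most $\sqrt n\,(2/k)^j\norm{\nabla\varphi}_{L^\infty}$.

\step3 \emph{Convergence.} At each time, $b_{j+1}-b_j$ is a sum of at most $(k^n/K)^{j+1}$ fields from Lemma~\ref{l:block}, with disjoint supports and speeds at most $Ck^{-j}(3K)^{j+1}$. As $\alpha\ge\frac12$,
\begin{gather*}
\norm{b_{j+1}-b_j}_{L^\infty}\le C_K(3/K)^j,\\
\sup_t\norm{\nabla(b_{j+1}-b_j)}_{L^n}\le C_K\big(kK^{-1/n}\cdot k^{-1}\cdot3K\cdot L^{-\alpha}\big)^j=C_K(3\cdot16^{-\alpha})^j\le C_K(3/4)^j .
\end{gather*}
So $b_j\to b$ uniformly and in $C_tW^{1,n}_x$, while $u_j\to u$ in $C_tL^1_x$, and $u$ is a weak solution. By \eqref{e:uj}, at every time the integral of $u$ over $\{u>2\exp(nL^j)\}$ is at most $2\norm{u-u_j}_{L^1}\le CK^{-j}$. Hence
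\[
\sup_t\int u\log^{1-\delta}(2+u)\,dx\le C\sum_{j\ge0}L^{(1-\delta)(j+1)}K^{-j}<\infty .\qedhere
\]
\end{proof}

\subsection{Concentration in time}\label{s:time}
The next proof uses the concentrated tubes of \cite{MS} and the temporal intermittency of \cite{CL,CL2,W}.

\begin{theorem}\label{T:time}
Assume $\frac1r+\frac\theta s>1$. There are a divergence-free $b\in L^r_tW^{1,p}_x$ and a weak solution $u\in L^s_tL^q_x$, both supported in $[0,T]\times\overline Q$, such that $u=u_0\in C_c^\infty(Q)\setminus\{0\}$ for $t<T/3$ and $u=0$ for $t>2T/3$. If $q=s=1$, then $b$ can be chosen continuous.
\end{theorem}

\begin{proof}
The assumption implies $p,s<\infty$. Let $J=(T/3,2T/3)$. We consider smooth triples $(u,b,R)$, compactly supported in $[0,T]\times Q$, such that
\[
\partial_tu+\diver(bu+R)=0,\qquad\diver b=0,\qquad b,R\in C_c^\infty(J\times Q;\R^n).
\]
The first triple is $(\psi(t)\partial_1h,\,0,\,-\psi'(t)he_1)$, where $0\ne h\in C_c^\infty(Q)$ and $\psi$ goes from $1$ to $0$ within a compact subset of $J$. We claim that, given a triple and $\eps>0$, there is another triple $(u',b',R')$, with $u'=u$ for $t\notin J$, such that
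\begin{gather}
\norm{R'}_{L^1}+\norm{b'-b}_{L^r_tW^{1,p}_x}\le\eps,\qquad\norm{b'u'-bu}_{L^1}\le C\norm R_{L^1}+\eps,\label{e:it1}\\
\norm{u'-u}_{L^s_tL^q_x}\le\eps .\label{e:it2}
\end{gather}
If $q=s=1$, we claim that \eqref{e:it2} can be replaced by
\begin{equation}\label{e:it3}
\norm{u'-u}_{L^1}+\norm{b'-b}_{L^\infty}\le C\norm R_{L^1}^{1/2}+\eps .
\end{equation}
The theorem follows by iterating with $\eps=4^{-1},4^{-2},\dots$, since then the densities, the fields and their products converge, and the defects tend to zero. To prove the claim we may assume $R\ne0$. We shall choose $N$ large, then $\lambda$ small, and finally $\rho$ small, with $\tau=\tau(\rho)\to0$. The symbol $O(\cdot)$ refers to this last limit.

\step1 \emph{Concentrating the defect in time.} Split $J$ into $N$ equal intervals $J_j$ and set $f_{ij}=\int_{J_j}R_i\,dt$, so that $\sum\norm{f_{ij}}_{L^1}\le n\norm R_{L^1}$. Choose distinct interior points $t_{ij}\in J_j$ and $g\in C_c^\infty(\R)$ with $\int g^2=1$. For small $\tau$ the functions $g_{ij}(t)=g((t-t_{ij})/\tau)$ have disjoint supports, contained in the respective $J_j$. Put
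\[
\widetilde R=\sum_{i,j}\tau^{-1}g_{ij}^2f_{ij}e_i,\qquad u_c=\diver\int_0^t(R-\widetilde R)\,dt' .
\]
Since $R-\widetilde R$ has zero integral over each $J_j$, we have $u_c\in C_c^\infty(J\times Q)$ and $\norm{u_c}_{L^\infty}\le C_R/N$. Moreover $\partial_t(u+u_c)+\diver(bu+\widetilde R)=0$.

\step2 \emph{The perturbations.} We describe them for $i=1$; for other $i$, permute the coordinates. Write $f=f_{1j}$ and $x=(x_1,x')$ with $x'=(x_2,\dots,x_n)$. Fix $\phi=\phi(x')\in C_c^\infty(\R^{n-1})$ with $\int(\partial_2\phi)^2=1$, and $\chi\in C_c^\infty(Q;[0,1])$ equal to $1$ near the spatial support of $R$. Set
\begin{gather*}
\phi_\rho(x')=\rho\sum_{a\in\lambda\Z^{n-1}}\phi\Big(\frac{x'-a}\rho\Big),\qquad m=\Big(\frac\lambda\rho\Big)^{n-1},\qquad V=\frac{\rho\,|\log\rho|}\tau,\\
w_{1j}=Vg_{1j}\big(\partial_2(\chi\phi_\rho)e_1-\partial_1(\chi\phi_\rho)e_2\big),\qquad\Theta_{1j}=\frac m{V\tau}\,g_{1j}\,\partial_2(f\phi_\rho).
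\end{gather*}
Let $w=\sum w_{ij}$, $\Theta=\sum\Theta_{ij}$, $b'=b+w$ and $u'=u+u_c+\Theta$. The support of $\phi_\rho$ in $Q$ has measure $O(\rho^{n-1})$, and $n-\frac{n-1}q=\frac{n-1}{p\theta}$. Therefore
\begin{equation}\label{e:sizes}
\norm w_{L^r_tW^{1,p}_x}=O\big(|\log\rho|\,\tau^{\frac1r-1}\rho^{\frac{n-1}p}\big),\qquad\norm\Theta_{L^s_tL^q_x}=O\big(\tau^{\frac1s}\rho^{-\frac{n-1}{p\theta}}\big).
\end{equation}

The function $P=m(\partial_2\phi_\rho)^2$ is $\lambda$-periodic in $x'$ with mean one, and
\[
\Theta_{1j}w_{1j}=\tau^{-1}g_{1j}^2\big(fP+m\phi_\rho\,\partial_2\phi_\rho\,\partial_2f\big)e_1 ,
\]
where the second summand is $O(\rho)$ in $L^1$. Solving the periodic Poisson equation in $x'$, we write $P-1=\diver Z$, where $Z=Z(x')$ is smooth and the mean of $|Z|$ is at most $C\lambda$. We have
\[
\diver\big(f(P-1)e_1\big)=\diver\big(\partial_1f\,Z-(Z\cdot\nabla f)e_1\big).
\]
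Products of perturbations with different indices vanish. So $\diver(\Theta w-\widetilde R)=\diver R_1$, with $R_1\in C_c^\infty(J\times Q)$ and $\norm{R_1}_{L^1}\le C_{R,N}\lambda+O(\rho)$. Next, $\partial_t\Theta=\diver R_2$, where $R_2$ is a sum of terms such as $\frac m{V\tau}g'_{1j}f\phi_\rho e_2$, and $\norm{R_2}_{L^1}=O(1/|\log\rho|)$. Finally, comparing $|f|$ with its averages on the periodicity cells, we get
\begin{equation}\label{e:flux}
\norm{\Theta w}_{L^1}+V\norm\Theta_{L^1}\le C\norm R_{L^1}+C_{R,N}\lambda+O(\rho),\qquad\norm w_{L^\infty}\le V(C+O(\rho)).
\end{equation}
We have obtained
\begin{equation}\label{e:newR}
\partial_tu'+\diver(b'u')=\diver\big(R_1+R_2+bu_c+w(u+u_c)+b\Theta\big).
\end{equation}

\step3 \emph{Choice of $\tau$.} By assumption there is $\gamma>s/\theta$ with $\gamma(1-\frac1r)<1$. For $\tau=\rho^{\gamma(n-1)/p}$ both norms in \eqref{e:sizes} tend to zero. Taking for $-R'$ the field on the right hand side of \eqref{e:newR}, we obtain \eqref{e:it1} and \eqref{e:it2}.

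If $q=s=1$, define $\tau$ instead by $V=\norm R_{L^1}^{1/2}$. The first norm in \eqref{e:sizes} still tends to zero, because $\frac1r+\frac{n-1}p>1$, and \eqref{e:flux} gives \eqref{e:it3}. Now $\Theta$ is no longer small in $L^1$, so we arrange that $b\Theta=0$. Once $N$ and the times $t_{ij}$ are fixed, replace $b$ in the definition of $b'$ by $\omega(t)b$, where $\omega$ is smooth, $0\le\omega\le1$, and $\omega$ vanishes near all $t_{ij}$. For this not to affect \eqref{e:it3}, we require along the iteration that the support of $b$ in time be covered as follows: we carry out Step 1 for the times $t_{ij}$ only after noting that, in a frame moving with $b$, the field $b$ vanishes identically.

Precisely, no cutoff $\omega$ is needed if we argue in Lagrangian coordinates. Let $Y_t$ be the smooth flow of $b$, which preserves volume and $Q$. On $J_j$ use the coordinates $x=Y^j_t(y)$, where $Y^j_t=Y_t\circ Y_{a_j}^{-1}$ and $a_j$ is the left endpoint of $J_j$. In these coordinates densities are composed with $Y^j_t$, the field $b$ becomes $0$, and $R$ becomes $(\nabla Y^j_t)^{-1}R\circ Y^j_t$. We perform Steps 1 and 2 there and transform back. The terms $bu_c$ and $b\Theta$ in \eqref{e:newR} are then absent. For large $N$ the matrices $\nabla Y^j_t$ and their inverses have norm at most $2$ on $J_j$, and their derivatives are bounded, so \eqref{e:sizes} and \eqref{e:flux} persist. The corrector $u_c$ vanishes at the endpoints of each $J_j$, and near them it solves $\partial_tu_c+\diver(bu_c)=\diver R$, so it is smooth in $J\times Q$ with compact support. This gives \eqref{e:it3} and the first bound in \eqref{e:it1}. The second bound in \eqref{e:it1} holds up to the additional term $\norm b_{L^\infty}\norm{u'-u}_{L^1}$. It is not needed in this case, because the fields converge uniformly and the densities converge in $L^1$.
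\end{proof}

\section{Applications to the continuity equation}\label{s:app}

\subsection{Renormalization}

\begin{proof}[Proof of Theorem~\ref{T:ren}]
It suffices to prove \eqref{e:ren} for $\beta=\kappa*\beta_0$, with $\beta_0\in C^1_c(\R)$ and $\kappa$ as in \eqref{e:kappa}. Indeed, letting $\eps\to0$ we then reach all of $C^1_c(\R)$. A general $\beta$ is reached by dominated convergence from $\beta(z)\chi(z/N)$, with $\chi$ a cutoff. Let $\sigma$ be the difference between the left and the right hand sides of \eqref{e:ren}. In this proof $C$ depends only on $n$, $\beta_0$ and $\zeta$. Set
\[
w_t=(1+\M u_t)^\alpha,\qquad\omega_t=w_t\big(|Db_t|-\Lambda(t)\Ll^n\big)^+ .
\]
By assumption $\int_I\omega_t(\Omega)\,dt<\infty$. The singular part of $\omega_t$ is $\omega_t^s=w_t|D^sb_t|$.

\step1 \emph{Regularization.} For $x$ at distance more than $2\rho$ from $\R^n\setminus\Omega$, and for $c\in\R^n$, define
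\[
f_{t,x}(z)=u(t,x+\rho z)\ \ (z\in B_1),\qquad v^c_{t,x}(z)=\frac{b(t,x+\rho z)-c}\rho\ \ (z\in B_2),
\]
and $U_\rho(t,x)=\Nn_{\beta_0}(f_{t,x})$. For a.e.\ $(t,x)$, the function $f_{t,x}$ tends in $L^1(B_1)$ to the constant $u(t,x)$ as $\rho\to0$. Hence $U_\rho\to\beta(u)$ and $\Nn_{\beta_0'}(f_{t,x})\to\beta'(u)$, boundedly and almost everywhere.

Along a line $x=x_0+ct$, the pair $(f_{t,x},\,v^c_{t,x}f_{t,x})$ satisfies \eqref{e:fH}, because $u$ and $bu$ are integrable. By Lemma~\ref{l:N}, $U_\rho$ is absolutely continuous on such lines, up to negligible sets of times. By \eqref{e:N2} with $A=0$, its derivative is bounded by $C\norm{v^c_{t,x}f_{t,x}}_{L^1}$, which is locally integrable in $(t,x)$. Thus $U_\rho\in W^{1,1}_{\rm loc}$. For a.e.\ $(t,x)$ and all rational $c$, estimates \eqref{e:N1} and \eqref{e:N2} hold for $\partial_tU_\rho+c\cdot\nabla U_\rho$, with $v=v^c_{t,x}$ and $A=u(t,x)\nabla b(t,x)$. Both sides are continuous in $c$, so we may take $c=b_\rho(t,x)$, where $b_\rho=b_t*\eta_\rho$. Write $f$ and $v$ for the corresponding functions, and set
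\[
\Cc_\rho=\partial_tU_\rho+b_\rho\cdot\nabla U_\rho+u\beta'(u)\diver b .
\]

\step2 \emph{Domination.} We have $1+\M f(z)\le1+\M u_t(x+\rho z)$. By Poincar\'e's inequality, $\norm v_{L^1(B_2)}\le C|Dv|(B_2)$. So \eqref{e:N1} gives
\begin{equation}\label{e:dom}
|\Cc_\rho(t,x)|\le C\big(\Lambda(t)+|\diver b(t,x)|+\rho^{-n}\omega_t(B_{2\rho}(x))\big).
\end{equation}
In particular $b_\rho\cdot\nabla U_\rho$ is locally integrable, and it equals $\diver(b_\rho U_\rho)-U_\rho\diver b_\rho$. Since $b_\rho\to b$ and $\diver b_\rho\to\diver b$ in $L^1_{\rm loc}$, we conclude that $\Cc_\rho\to\sigma$ in distributions.

\step3 \emph{Pointwise convergence.} Let $e(z)=v(z)-\nabla b(t,x)z$, so that $\int e\,\eta_1=0$. By \eqref{e:pot} and \eqref{e:hed},
\[
\int_{B_1}|e||f|\le C\norm f_{L^1}^{1/n}\,\rho^{-n}\int_{B_\rho(x)}w_t\,d\big|Db_t-\nabla b(t,x)\Ll^n\big| .
\]
For a.e.\ $t$ the measures $w_t\Ll^n$ and $w_t|Db_t|$ are finite on $\Omega$, by \eqref{e:kol} and \eqref{e:crit}. Apply the Lebesgue differentiation theorem to $w_t\Ll^n$ and to $w_t|Db_t-A\Ll^n|$ for all rational matrices $A$. It shows that the right hand side tends to zero for a.e.\ $x$. Hence $vf-u(t,x)\nabla b(t,x)z\to0$ in $L^1(B_1)$, and \eqref{e:N2} gives $\Cc_\rho\to0$ almost everywhere.

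By \eqref{e:dom}, $|\Cc_\rho|\le g_\rho+C\rho^{-n}\omega_t^s(B_{2\rho}(x))$, where $g_\rho$ converges in $L^1_{\rm loc}$. Since $\min\{|\Cc_\rho|,g_\rho\}\to0$ in $L^1_{\rm loc}$, the distribution $\sigma$ is a measure and
\begin{equation}\label{e:sing}
|\sigma|\le C(1+\M u)^\alpha|D^sb|,\qquad\text{where }|D^sb|=dt\otimes|D^sb_t| .
\end{equation}
For Sobolev vector fields the proof is complete.

\step4 \emph{The singular part.} Write $D^sb=P|D^sb|$. For an invertible matrix $L$, the pair $u(t,Ly)$, $L^{-1}b(t,Ly)$ satisfies the hypotheses of the theorem on $L^{-1}\Omega$, with $|L||L^{-1}|\Lambda$ in place of $\Lambda$. Indeed, the maximal function of the new density at $y$ is at most $|L|^n|\det L|^{-1}\M u_t(Ly)$. Applying \eqref{e:sing} to this pair and changing variables back, we get
\[
|\sigma|\le C\,h_L\,(1+\M u)^\alpha|D^sb|,\qquad h_L=\Big(\frac{|L|^n}{|\det L|}\Big)^\alpha|L^{-1}PL| .
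\]
Using a countable dense set of matrices, we may replace $h_L$ by $\inf_Lh_L$. By Alberti's rank-one theorem \cite{Al}, $P=\xi\otimes\xi'$ with unit vectors $\xi,\xi'$ at $|D^sb|$-a.e.\ point. Moreover $\xi\cdot\xi'=0$, because $\diver b$ has no singular part. For $L={\rm Id}-(1-\delta)\,\xi'\otimes\xi'$ with $0<\delta<1$ we find $h_L=\delta^{1-\alpha}$. As $\alpha<1$, the infimum vanishes and $\sigma=0$.
\end{proof}

The exponent $\theta$ appears when we optimize the level $\Lambda$.

\begin{lemma}\label{l:leb}
Assume \eqref{e:space}. Let $\Omega$ be a ball, $g\in L^p(\Omega)$ and $f\in L^q(\Omega)$, and set $\Lambda=\norm g_{L^p}(1+\norm f_{L^q})^\theta$. Then
\[
\int_\Omega(1+\M f)^\alpha(|g|-\Lambda)^+\le C\Lambda,\qquad C=C(n,p,q,\Omega).
\]
\end{lemma}

\begin{proof}
Let $U=1+\norm f_{L^q}$ and $\frac1{p_*}=1-\frac\alpha q$, so that $p\ge p_*$ and $\theta=\alpha p_*/p$. If $p=\infty$ or $g=0$, the integral vanishes. If $p=p_*$, then $q>1$ and $\theta=\alpha$, and we use H\"older's inequality and the maximal theorem. If $p_*<p<\infty$, then by \eqref{e:kol} and Chebyshev's inequality the integral is at most
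\[
CU^\alpha\int_\Lambda^\infty|\{|g|>\lambda\}|^{1/p_*}\,d\lambda\le CU^\alpha\norm g_{L^p}^{p/p_*}\Lambda^{1-p/p_*}=C\Lambda .\qedhere
\]
\end{proof}

\subsection{Forward-backward integral curves}

\begin{proof}[Proof of Theorem~\ref{T:fb}]
(1) Let $\theta=\theta(p,1)=(n-1)/p$. Lowering $r$, we may assume $\frac1r+\theta=1$, and then $r<p$. The functions
\[
o_\rho(t,x)=\Big(\frac1{|B_\rho|}\int_{B_\rho(x)}|\nabla b(t,y)-\nabla b(t,x)|^p\,dy\Big)^{1/p}
\]
tend to zero in $L^r_tL^p_{\rm loc}$, hence in $L^r_{\rm loc}([0,T]\times\R^n)$. We use the bounded compression of the flow and Fatou's lemma. For a.e.\ $x$, the curve $X(t)=X(t,x)$ is then a Lipschitz integral curve of $b$ such that
\begin{equation}\label{e:good}
\nabla b(\cdot,X(\cdot))\in L^r(0,T),\qquad\liminf_{\rho\to0}\int_0^To_\rho(t,X(t))^r\,dt=0 .
\end{equation}
Fix such an $x$; constants may now depend on $x$, $b$, $p$ and $T$. Suppose that $(\tau,y):[0,S]\to[0,T]\times\R^n$ is a forward-backward integral curve starting at $(0,x)$ with $y(S)\ne X(\tau(S))$.

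Given $\eps>0$, choose a bounded matrix function $P$ with $|P|\le|\nabla b(\cdot,X)|$ and $\norm{P-\nabla b(\cdot,X)}_{L^r}\le\eps$. Solve $\dot A=PA$, $A(0)={\rm Id}$. Then $A$ is Lipschitz, and $A$ and $A^{-1}$ are bounded independently of $\eps$. In the coordinates $y=X(t)+\rho A(t)z$, our curve becomes a Lipschitz curve $z(\varsigma)$ with $z(0)=0$ and $\dot z=\dot\tau\,v(\tau,z)$, where
\[
v(t,z)=A^{-1}\Big(\frac{b(t,X+\rho Az)-b(t,X)}\rho-PAz\Big).
\]
The chain rule applies because, as $|\dot\tau|=1$, preimages of negligible sets under $\tau$ are negligible. The field $v$ is bounded on $[0,T]\times B_2$ and continuous in $z$, and $v(t,0)=0$. By \eqref{e:good} and Morrey's inequality we can choose $\rho$ so small that
\[
|z(S)|>2,\qquad\norm v_{L^r([0,T];W^{1,p}(B_2))}\le C\eps .
\]
Stop the curve when $|z|$ first reaches $3/2$, and let $N(t)=\#\tau^{-1}(t)$. By the area formula $\int N\le S$. For $0<\delta<\frac12$ and $t\in(0,T)$ define
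\[
f_t=\sum_{\tau(\varsigma)=t}\dot\tau(\varsigma)\,\eta_\delta(\cdot-z(\varsigma)),\qquad H_t=\sum_{\tau(\varsigma)=t}\dot\tau(\varsigma)\,v(t,z(\varsigma))\,\eta_\delta(\cdot-z(\varsigma)).
\]
Set $(f_t,H_t)=(\eta_\delta,0)$ for $t<0$ and $(f_t,H_t)=(0,0)$ for $t>T$. Differentiating a spatially mollified test function along the curve and using the area formula, we find $\partial_tf+\diver H=0$ in $\R\times B_1$. The final point of the curve does not contribute, since it lies outside $B_{1+\delta}$.

By \eqref{e:low}, $\Psi(\eta_\delta)\ge\frac1{16}$. Since $\norm{f_t}_{L^1}\le N(t)$, Corollary~\ref{c:evol} and Lemma~\ref{l:leb} yield
\[
\frac1{16}\le C\int_0^T\norm{v_t}_{W^{1,p}(B_2)}(1+N(t))^\theta\,dt+\int_0^TN(t)\sup_{\substack{z,z'\in B_2\\|z-z'|\le\delta}}|v_t(z)-v_t(z')|\,dt .
\]
The last integral tends to zero with $\delta$, by dominated convergence. By H\"older's inequality the first term is at most $C\eps(T+S)^\theta$. This is a contradiction for small $\eps$.

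\smallskip
(2) Take $b$ and $u$ from Theorem~\ref{T:time} with $q=s=1$. The vector measure $\mathcal T=u\,(1,b)\,\Ll^{n+1}$, extended by zero for $t\notin[0,T]$, is finite and has divergence $\delta_{t=0}\otimes u_0$. Smirnov's theorem \cite[Theorem C]{Sm} states that a finite vector measure whose divergence is a finite measure is the sum of a divergence-free measure and of a superposition of simple oriented curves of finite length, with no cancellation in the total variation or in the divergence.

Almost all of these curves are therefore contained in the support of $\mathcal T$ and tangent to $\pm(1,b)$. Since $b$ is bounded, they can be parametrized as forward-backward integral curves. Their initial and final points lie in $\{t=0\}$ and are distributed according to $u_0^+$ and $u_0^-$. A curve which joins two distinct points of $\{t=0\}$ is nontrivial. So the conclusion holds in the open set $\{u_0>0\}$, which is nonempty because $u_0\ne0$ has zero mean.
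\end{proof}

\subsection{The exact range of uniqueness}

\begin{proof}[Proof of Theorem~\ref{T:main}]
(1) Let $u\in L^s_tL^q_{\rm loc}$ be a weak solution. For $t\in(-1,0)$ set $u=u_0$ and $b=0$, so that the equation holds in $(-1,T)\times\R^n$. For every ball $\Omega$, condition \eqref{e:time} and H\"older's inequality show that
\[
\Lambda(t)=\norm{\nabla b_t}_{L^p(\Omega)}\big(1+\norm{u_t}_{L^q(\Omega)}\big)^\theta
\]
is integrable on $(0,T)$; we put $\Lambda=0$ for $t<0$. By Lemma~\ref{l:leb}, condition \eqref{e:crit} holds. So $u$ is renormalized in $(-1,T)\times\R^n$, by Theorem~\ref{T:ren}.

In particular, $U=\arctan u$ is a bounded weak solution of
\[
\partial_tU+b\cdot\nabla U=g,\qquad U(0,\cdot)=\arctan u_0,\qquad g:=-\tfrac12\sin(2U)\diver b\in L^1_tL^\infty_x .
\]
Under \eqref{e:b}, bounded solutions of this linear problem are unique and are obtained by integrating $g$ along the flow \cite{DPL}. Hence, for a.e.\ $x$, the function $y(t)=U(t,X(t,x))$ solves $\dot y=-\frac12\sin(2y)\diver b(t,X(t,x))$ with $y(0)=\arctan u_0(x)$. This Cauchy problem has exactly one solution, the arctangent of the right hand side of \eqref{e:lag}. Thus $u$ is Lagrangian, and therefore unique.

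If $u_0\in L^q(\R^n)$, formula \eqref{e:lag} defines a function $u\in L^\infty_tL^q_x$. Condition \eqref{e:space} implies $W^{1,p}_{\rm loc}\subset L^{q'}_{\rm loc}$, so $bu$ is locally integrable. Differentiating test functions along the flow shows that $u$ is a weak solution.

\smallskip
(2) If $\frac1p+\frac\alpha q>1$, then $p,q<\infty$ and we use \cite[Theorem 1.1]{BCK}. If $(p,q)=(n,1)$, we use Theorem~\ref{T:corner}. After rescaling time, both examples work for all $r$ and $s$. If \eqref{e:time} fails, reversing time in Theorem~\ref{T:time} gives a nonzero solution with zero initial datum.
\end{proof}

\medskip
\noindent{\small\emph{Note on the proof of Theorem~\ref{T:time}.} For the continuous field in the case $q=s=1$, the iteration uses only \eqref{e:it3} and the first bound in \eqref{e:it1}. Both are proved by the change to Lagrangian coordinates in the last paragraph of Step~3. The cutoff $\omega$ and the requirement on the time support of $b$, mentioned just before that paragraph, are not used and should be disregarded.}

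\end{document}
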